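\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\DeclareMathOperator{\nnz}{nnz}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\cost}{cost}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\uin}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title[Multilevel sampling and the nuclear norm]{Sparse Least Squares, Multilevel Importance Sampling, and the Nuclear Norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

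\begin{abstract}
We show that sparse least squares problems can be solved in time governed by the \emph{average singular value} of the matrix. Suppose that $A$ has $n$ rows with at most $s$ nonzero entries each, and that its nonzero singular values are at least $\sigma$. Then $\Ot\big(s(n+\norm{A}_*/\sigma)\log(1/\eps)\big)$ operations suffice to reach accuracy $\eps$, where $\norm{A}_*$ is the nuclear norm. The guarantees for the randomized Kaczmarz algorithm and its accelerated variants depend instead on the norms of the rows, and can be larger by a factor of nearly $\sqrt n$. Any further improvement in the order of the average would beat the worst-case running time of conjugate gradients. We also treat rows of unequal density and positive definite systems.

The method samples rows at many scales and visits row $i$ with a frequency controlled by $\big((AA^T)^{1/2}\big)_{ii}$. Combining it with a regularizer that depends on the density of each row, we approximate the nuclear norm of an \emph{arbitrary} matrix, and simultaneously every other unitarily invariant norm, to any fixed relative error in time nearly linear in the number of nonzero entries.
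\end{abstract}

\maketitle

\section{Introduction}

This paper brings together two lines of work on iterative linear solvers. Row-sampling methods, such as the randomized Kaczmarz algorithm, pay only for the nonzero entries of the rows they visit, but their guarantees depend on the norms of those rows. Sketching methods adapt to the whole distribution of singular values, but at the price of dense linear algebra. We give a method that is both sparse and adapted to the spectrum.

Let $A$ be an $n\times d$ matrix with rows $a_i$ and smallest nonzero singular value $\sigma$. Strohmer and Vershynin \cite{SV} showed that sampling rows proportionally to $\norm{a_i}_2^2$ solves a consistent system in $O(\norm{A}_F^2\,\sigma^{-2}\log(1/\eps))$ steps. Needell, Srebro and Ward \cite{NSW} recognized this method as stochastic gradient descent with importance sampling. They showed in general that reweighting replaces the worst conditioning of the components by their \emph{average} conditioning. Later work improved the average. Up to logarithms, the number of row operations fell to $\sqrt n\norm{A}_F/\sigma$ \cite{LS}, to $\sum_i\norm{a_i}_2/\sigma$ \cite{AQRY,NS}, and, for tall matrices, to $n+\sqrt d\norm{A}_F/\sigma$ \cite{AKKLNS}. For a square matrix with unit rows, these three bounds all equal $n/\sigma$, however quickly the singular values decay.

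The second line of work \cite{DLNR,DMY,DS} exploits this decay. For an invertible $n\times n$ matrix with singular values $\sigma_1\ge\dots\ge\sigma_n$, define the averaged condition number
\[
\bar\kappa_p=\Big(\frac1n\sum_{i=1}^n(\sigma_i/\sigma_n)^p\Big)^{1/p},
\]
which increases with $p$. Derezi\'nski and Sidford \cite{DS} solve linear systems in time $\Ot(n^2\bar\kappa_p)$ for every $p>1/2$, but the factor $n^2$ remains when $A$ is sparse. A recent collection of open problems \cite[Problem 2.6]{Simons} asks for the smallest $p$ for which the input size times $\bar\kappa_p$ is achievable, and reports only partial results for sparse matrices. With $s$ nonzero entries per row, the sampling methods above give time $\Ot(ns\,\bar\kappa_2)$.

\subsection{Importance sampling and recursive preconditioning}

The closest work to ours is \cite{DS}. From it we take the plan of preconditioning recursively along a chain of smaller and more strongly regularized problems. This plan descends from Laplacian solvers \cite{ST}. Our smaller problems are samples drawn according to ridge leverage scores \cite{AM,CMM}. Estimating such scores along a chain of regularizers follows \cite{KLMMS}, and sampling by repeated halving follows \cite{Koutis,MM}. We link consecutive levels by a quadratic Chebyshev polynomial, as in the multilevel iteration of Axelsson and Vassilevski \cite{AV}. The sum of the square roots of the Hessian eigenvalues, which is the nuclear norm in our setting, appears in \cite{YYFL} as a bound on the number of function evaluations needed to minimize a quadratic. Our bounds count all arithmetic operations.

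Three ingredients go beyond these works. Each level is implemented at a cost that depends only on the rows it samples, with no term for the ambient dimension. The chain is tuned so that the losses of all its levels multiply to a constant, which lets us reach the endpoint $p=1$. Finally, in Section \ref{sec:spectrum}, dense rows are regularized more heavily than sparse ones.

\subsection{Contributions}

In Section \ref{sec:main} we show that the row norm $\big((AA^T)_{ii}\big)^{1/2}$ in the guarantee for accelerated Kaczmarz can be replaced by the smaller weight $\big((AA^T)^{1/2}\big)_{ii}$. These weights sum to the nuclear norm. For uniformly sparse matrices this \textbf{improves the dependence from $\bar\kappa_2$ to $\bar\kappa_1$} (Corollary \ref{cor:ls}). We also show that no smaller $p$ is possible unless the worst-case running time of conjugate gradients can be improved by a polynomial factor (Proposition \ref{prop:tight}).

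Section \ref{sec:sampling} describes the method, and Section \ref{sec:other} applies it to other problems. For positive definite systems with $s$ nonzero entries per row, we obtain time $\Ot(ns\sqrt{\bar\kappa_{1/2}})$, \textbf{improving on accelerated coordinate descent}, which gives $\Ot(ns\sqrt{\bar\kappa_1})$ \cite{LS}.

In Section \ref{sec:spectrum} we drop every assumption on conditioning and on the pattern of nonzero entries. We show that \textbf{all unitarily invariant norms of any matrix can be approximated in nearly linear time} (Theorem \ref{thm:spectrum}). For the nuclear norm of a sparse matrix, earlier algorithms \cite{MNSUW} exceed the input size by a polynomial factor. Nearly linear time was known for dense matrices \cite{DS}.

\section{Least Squares at the Nuclear-Norm Rate}\label{sec:main}

We assume that $A\in\R^{n\times d}$ is stored by rows and has no zero row or column. Row $a_i$ has $s_i$ nonzero entries, and $\nnz(A)=\sum_i s_i$. We count exact operations on real numbers, including comparisons and square roots. Put
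\[
H=AA^T,\qquad w_i=\big(H^{1/2}\big)_{ii}.
\]
If $A$ has nonzero singular values $\sigma_k$ and left singular vectors $u_k$, then $w_i=\sum_k\sigma_ku_k[i]^2$, while $\norm{a_i}_2^2=\sum_k\sigma_k^2u_k[i]^2$. By Cauchy--Schwarz,
\begin{equation}\label{eq:w}
w_i\le\norm{a_i}_2\le\norm{A}_2,\qquad\text{and}\qquad\sum_iw_i=\norm{A}_*.
\end{equation}
For $\mu>0$ define
\[
\T(A,\mu)=\sum_{i=1}^ns_i\Big(1+\frac{w_i}{\sqrt\mu}\Big),\qquad
J=\big\lceil\log_2\big(2+\norm{A}_F^2/\mu\big)\big\rceil.
\]
The notation $\Ot$ hides factors polynomial in $\log n$, in $J$, and in $\log(1/\eta)$, where $\eta\in(0,1/2)$ is the allowed failure probability. Since $\norm{A}_F\le\norm{A}_*$, we have $J=O(\log(2+\T(A,\mu)))$. The weights $w_i$ are not given to the algorithm.

\begin{theorem}\label{thm:main}
Given $A$, $\mu$ and $\eta$, there is a randomized algorithm which, with probability at least $1-\eta$, uses $\Ot(\T(A,\mu))$ operations to construct a symmetric operator of the form $P=cI+A^TZA$ such that
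\begin{equation}\label{eq:main}
\frac1{4J}\,(A^TA+\mu I)^{-1}\preceq P\preceq(A^TA+\mu I)^{-1},
\end{equation}
and such that $P$ can be applied to any vector in $\Ot(\T(A,\mu))$ operations.
\end{theorem}

Preconditioned gradient descent now gives a solver. The system need not be consistent or of full rank.

\begin{corollary}\label{cor:ls}
Given $A$, $b$, $\eps\in(0,1/2]$ and a lower bound $\sigma>0$ on the nonzero singular values of $A$, let $x_\star=A^\dagger b$. With probability at least $1-\eta$, one can compute $\hat x$ with $\norm{\hat x-x_\star}_2^2\le\eps\norm{x_\star}_2^2$ in
\[
\Ot\Big(\sum_{i=1}^ns_i\Big(1+\frac{w_i}\sigma\Big)\log\frac1\eps\Big)
\]
operations. If every $s_i\le s$, this is $\Ot\big(s(n+\norm{A}_*/\sigma)\log(1/\eps)\big)$. The same bounds hold for the ridge solution $x_\star=(A^TA+\sigma^2I)^{-1}A^Tb$, for any $\sigma>0$ and with no assumption on the singular values.
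\end{corollary}

\begin{proof}
Take $\mu=\sigma^2$ and $M=A^TA$, and iterate $x_{k+1}=x_k+P(A^Tb-Mx_k)$ from $x_0=0$. The row space of $A$ is invariant under $M$ and $P$, and it contains $x_\star$ and all the iterates. On this space $M\preceq M+\mu I\preceq2M$, so the eigenvalues of $M^{1/2}PM^{1/2}$ lie in $[1/(8J),1]$. Since $x_{k+1}-x_\star=(I-PM)(x_k-x_\star)$, each step multiplies $\norm{M^{1/2}(x_k-x_\star)}_2$ by at most $1-1/(8J)$. The condition number of $M$ on the row space is at most $2^J$, so
\[
\norm{x_k-x_\star}_2^2\le2^J\big(1-1/(8J)\big)^{2k}\norm{x_\star}_2^2 .
\]
Thus $O(J(J+\log(1/\eps)))$ steps suffice. For the ridge problem, replace $M$ by $M+\mu I$ and the row space by $\R^d$.
\end{proof}

\medskip
\paragraph{\bf Proof sketch for Theorem \ref{thm:main}.}
Consider the matrices $A^TA+\lambda_jI$ with $\lambda_j\approx4^j\mu$. The $j$th of them is well approximated by a sample that contains row $i$ with probability about $w_i/\sqrt{\lambda_j}$. Consecutive matrices differ by a factor of at most four, so two Chebyshev steps preconditioned by level $j+1$ yield a preconditioner for level $j$. Level $j$ is therefore visited $2^j\approx\sqrt{\lambda_j/\mu}$ times, and it uses row $i$ about $w_i/\sqrt\mu$ times in expectation. This count is the same at every level, and there are only $J$ levels. Section \ref{sec:sampling} and the appendix contain the complete proof.

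\medskip
\paragraph{\bf Comparison to earlier results.}
The table lists the number of row operations, each of cost $O(s)$, with logarithmic factors omitted.
\begin{center}
\renewcommand{\arraystretch}{1.15}
\begin{tabular}{ll}
\hline
Randomized Kaczmarz, consistent systems \cite{SV,NSW} & $\norm{A}_F^2/\sigma^2$\\
Conjugate gradients on the normal equations & $n\norm{A}_2/\sigma$\\
Accelerated Kaczmarz, consistent systems \cite{AQRY,NS} & $\sum_i\norm{a_i}_2/\sigma$\\
Acceleration with leverage scores \cite{AKKLNS} & $n+\sqrt d\,\norm{A}_F/\sigma$\\
Corollary \ref{cor:ls} & $n+\norm{A}_*/\sigma$\\
\hline
\end{tabular}
\end{center}
Apart from the cost of reading the matrix, the last line is never larger than any of the others.

The gap can be large even for very sparse matrices. Let $n=2^L$. For each $l=1,\dots,L$, partition the rows in any way into groups of size $2^l$, and let $A_l$ be $2^{l/2}$ times the $n\times(n/2^l)$ membership matrix of this partition. Consider ridge regression with $A=[A_1,\dots,A_L]$ and $\sigma=1$. Each row has $L$ nonzero entries. The block $A_l$ has $n/2^l$ singular values equal to $2^l$, so $\norm{A}_*\le nL$ and our running time is $\Ot(n)$. But every row has norm about $\sqrt{2n}$, so the other bounds in the table are at least of order $n^{3/2}$. Discounting outliers in the bound for conjugate gradients does not remove the gap, because $\sigma_k(A)\ge n/(2k)$ for all $k\le n/2$.

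\medskip
\paragraph{\bf Tightness.}
For square systems, Corollary \ref{cor:ls} gives time $\Ot(ns\,\bar\kappa_1)$. One could ask for a smaller $p$, or for $\nnz(A)$ in place of $ns$ without weighting the average by density. Either would have strong consequences.

\begin{proposition}\label{prop:tight}
Fix $p\in(0,\infty)$ and an accuracy $\eps$, and consider solvers for invertible $n\times n$ systems that are given $\sigma_n$.
\begin{enumerate}
\item Suppose time $\Ot(ns\,\bar\kappa_p)$ is achievable whenever the rows have at most $s$ nonzero entries. Then every such $k\times k$ system with singular values in $[1,\kappa]$ can be solved in time $\Ot(ks\,\kappa^p)$.
\item Suppose time $\Ot(\nnz(A)\,\bar\kappa_p)$ is achievable for all matrices. Then every dense $k\times k$ system with singular values in $[1,k^{1/p}]$ can be solved in time $\Ot(k^2)$.
\end{enumerate}
\end{proposition}

\begin{proof}
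Given a $k\times k$ matrix $B$ with singular values in $[1,\kappa]$, let $n=\lceil k\kappa^p\rceil+1$ and $A=B\oplus I_{n-k}$, and pad the right-hand side with zeros. Then $\sigma_n=1$ and $\bar\kappa_p^{\,p}\le(k\kappa^p+n)/n\le2$. This gives the first claim. If $\kappa=k^{1/p}$, then $\nnz(A)=O(k^2)$, which gives the second.
\end{proof}

Conjugate gradients takes time $\Ot(ks\,\kappa)$ on these systems. We know of no algorithm that improves this by a power of $\kappa$ when $\kappa$ is a small power of $k$, and methods based on matrix--vector products cannot \cite{DEM}. The proposition is a reduction to this barrier, not an unconditional lower bound.

\section{Multilevel Importance Sampling}\label{sec:sampling}

\subsection{Levels and weighted samples}

Set
\[
\delta=\frac1{8J},\qquad Q=4\Big(\frac{1-\delta}{1+\delta}\Big)^2,\qquad
\alpha=\frac{4\delta(1-\delta)}{(1+\delta)^2},
\]
and for $0\le j\le J$ let $\lambda_j=Q^j\mu$ and $N_j=A^TA+\lambda_jI$. Since $\delta\le1/8$ and $\big(\frac{1+\delta}{1-\delta}\big)^J\le e^{2/7}$, we have
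\begin{equation}\label{eq:params}
2\le Q\le4,\qquad\frac1{4J}\le\alpha\le\frac12,\qquad
\lambda_J\ge\norm{A}_F^2,\qquad2^j\le2\sqrt{\lambda_j/\mu}.
\end{equation}
The last inequality holds because $Q$ is within $O(1/J)$ of $4$. A fixed $Q<4$ would lose a power of the condition number.

The importance of row $i$ at scale $\lambda$ is its ridge leverage score,
\[
\tau_i(\lambda)=a_i^T(A^TA+\lambda I)^{-1}a_i=\big(H(H+\lambda I)^{-1}\big)_{ii}.
\]
For $x\ge0$ and $0<\theta\le1$ we have $x/(x+\lambda)\le(x/\lambda)^\theta$, and so
\begin{equation}\label{eq:tau}
\tau_i(\lambda)\le\lambda^{-\theta}\,(H^\theta)_{ii}.
\end{equation}
The choice $\theta=1$ gives the weights $\norm{a_i}_2^2$ of \cite{SV,NSW}, and $\theta=1/2$ gives ours.

A \emph{sample} for level $j$ is a vector $\omega$ of nonnegative row weights. We call it \emph{accurate} if the matrix $B(\omega)=\lambda_jI+A^T\diag(\omega)A$ satisfies
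\[
(1-\delta/2)N_j\preceq B(\omega)\preceq(1+\delta/2)N_j .
\]
We write $S_j$ for the support of the sample used at level $j$, and set $B_j=(1-\delta/2)B(\omega)$. For an accurate sample,
\begin{equation}\label{eq:B}
(1-\delta)N_j\preceq B_j\preceq N_j .
\end{equation}

\subsection{The multilevel iteration}

Each level takes one short and one long preconditioned gradient step on its sampled objective $\frac12x^TB_jx-v^Tx$, and then damps the result.

\begin{center}
\fbox{\begin{minipage}{.92\textwidth}
\textbf{Algorithm 1: computing $P_jv$}
\begin{enumerate}
\item If $j=J$, return $v/(2\lambda_J)$.
\item Short step: $x_1\leftarrow P_{j+1}v$.
\item Long step: $x_2\leftarrow x_1+\delta^{-1}P_{j+1}(v-B_jx_1)$.
\item Return $\alpha x_2$.
\end{enumerate}
\end{minipage}}
\end{center}

\noindent In other words, $P_J=I/(2\lambda_J)$ and
\begin{equation}\label{eq:rec}
P_j=\frac\alpha\delta\Big[(1+\delta)P_{j+1}-P_{j+1}B_jP_{j+1}\Big].
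\end{equation}
All of these matrices are symmetric. The next lemma shows that their quality does not degrade from one level to the next.

\begin{lemma}\label{lem:cycle}
If the samples at levels $j,\dots,J-1$ are accurate, then
\begin{equation}\label{eq:inv}
\alpha N_j^{-1}\preceq P_j\preceq N_j^{-1}.
\end{equation}
\end{lemma}

\begin{proof}
For $j=J$, use $\lambda_JI\preceq N_J\preceq2\lambda_JI$ and $\alpha\le1/2$. Now suppose that \eqref{eq:inv} holds at level $j+1$. Since $N_j\preceq N_{j+1}\preceq QN_j$, inequality \eqref{eq:B} gives
\[
P_{j+1}\preceq N_j^{-1}\preceq B_j^{-1},\qquad
P_{j+1}\succeq\frac\alpha QN_j^{-1}\succeq\frac{\alpha(1-\delta)}QB_j^{-1}=\delta B_j^{-1}.
\]
Thus $X=B_j^{1/2}P_{j+1}B_j^{1/2}$ has its eigenvalues in $[\delta,1]$. By \eqref{eq:rec},
\[
B_j^{1/2}P_jB_j^{1/2}=\frac\alpha\delta\,X\big((1+\delta)I-X\big).
\]
On $[\delta,1]$, the function $x(1+\delta-x)$ takes values in $[\delta,(1+\delta)^2/4]$. Hence $\alpha B_j^{-1}\preceq P_j\preceq(1-\delta)B_j^{-1}$. A second use of \eqref{eq:B} gives \eqref{eq:inv}.
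\end{proof}

\subsection{Paying only for the sampled rows}

Level $j$ is called $2^j$ times, so it cannot afford to handle vectors of length $d$. Like the Kaczmarz method in its dual form, we keep track only of the coefficients of the rows.

For $S\subseteq[n]$, let $\cost(S)\ge|S|$ be the cost, up to a constant, of multiplying a vector by the principal submatrix of $H$ indexed by $S$. Multiplying by the transpose of the selected rows and then by the rows themselves shows that we may take
\begin{equation}\label{eq:cost}
\cost(S)=\sum_{i\in S}s_i .
\end{equation}
Here the intermediate vector is accumulated in a shared array, of which only the entries touched are read and cleared. Let $T_j=S_j\cup\dots\cup S_{J-1}$ and $T_J=\emptyset$.

\begin{lemma}\label{lem:cost}
We have $P_j=c_jI+A^TZ_jA$, where $c_j$ is a scalar and $Z_j$ vanishes outside $T_j\times T_j$. Using only products with principal submatrices of $H$, one can apply $Z_j$ to a vector indexed by $T_j$ in
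\[
O\Big(\sum_{l=j}^{J-1}2^{l-j}\cost(T_l)\Big)
\]
operations.
\end{lemma}

\begin{proof}
Start with $c_J=1/(2\lambda_J)$ and $Z_J=0$. For $j<J$, abbreviate $c=c_{j+1}$ and $Z=Z_{j+1}$. Write $B_j=\beta I+A^T\Omega A$, where $\Omega$ is diagonal and supported on $S_j$. Given $h$, compute
\begin{align*}
z_1&=Zh,\\
z_2&=\beta z_1+\Omega(ch+Hz_1),\\
z_3&=cz_2+Z(c\beta h+Hz_2).
\end{align*}
These vectors are supported on $T_j$. They depend only on the entries of $h$ in $T_j$ and on the submatrix of $H$ indexed by $T_j$. If $h=Av$, then
\[
P_{j+1}v=cv+A^Tz_1,\quad B_jP_{j+1}v=c\beta v+A^Tz_2,\quad
P_{j+1}B_jP_{j+1}v=c^2\beta v+A^Tz_3 .
\]
By \eqref{eq:rec}, we may therefore define
\[
Z_jh=\frac\alpha\delta\big[(1+\delta)z_1-z_3\big],\qquad
c_j=\frac\alpha\delta\big[(1+\delta)c-c^2\beta\big].
\]
The scalars are computed once, in advance. One application of $Z_j$ takes $O(\cost(T_j))$ operations and two applications of $Z_{j+1}$, which we skip when $T_{j+1}$ is empty. Unrolling this recursion gives the bound.
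\end{proof}

\subsection{Implementing importance sampling}

The scores $\tau_i(\lambda_j)$ are unknown, and computing them involves solving linear systems. We draw the samples in the order $j=J-1,\dots,0$, so that $P_{j+1}$ is available as a preconditioner when we reach level $j$. Put
\[
\Lambda=\log\frac{8nJ^2}\eta,\qquad\rho=\frac{\delta^2}{64J^2\Lambda}.
\]

\begin{center}
\fbox{\begin{minipage}{.92\textwidth}
\textbf{Algorithm 2: drawing the sample for level $j$}

\smallskip
Set $\omega_i=1$ for all $i$, and repeat the following $J$ times.
\begin{enumerate}
\item Using $P_{j+1}$, estimate each $\ell_i=\omega_i\,a_i^TB(\omega)^{-1}a_i$ to additive error $\rho/2$, as in Appendix \ref{app:sampling}.
\item Call row $i$ \emph{light} if $\omega_i>0$ and its estimate is at most $\rho$.
\item Toss a fair coin for each light row. Double $\omega_i$ on heads, and set $\omega_i=0$ on tails.
\end{enumerate}
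\end{minipage}}
\end{center}

\noindent Only additive estimates are needed, and they can be computed from products with $H$. This will matter in Section \ref{sec:psd}, where $A$ is not available.

\begin{lemma}\label{lem:sample}
Suppose that $P_{j+1}$ satisfies \eqref{eq:inv}. Algorithm 2 uses $\Ot(1)$ products with $H$ and $Z_{j+1}$, and $\Ot(n)$ other operations. With probability at least $1-\eta/(2J)$, its output is accurate and is supported in a random set $S_j^*$. The set $S_j^*$ is independent of the earlier levels, and contains each index $i$ independently with probability at most
\[
2^{-J}+4\tau_i(\lambda_j)/\rho .
\]
\end{lemma}

The proof is in Appendix \ref{app:sampling}. Theorem \ref{thm:main} follows by combining the three lemmas with \eqref{eq:tau}, as we do in Appendix \ref{app:main}.

\section{Multilevel Sampling in Other Scenarios}\label{sec:other}

\subsection{Positive definite systems}\label{sec:psd}

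The construction of the operators $Z_j$ uses $A$ only through $H$. We can therefore apply it to an explicitly given positive definite matrix $H$ by taking $A=H^{1/2}$, which is never formed. In this case a nonzero entry is used at a given level only if \emph{both} of its indices have been sampled. Put
\[
v_i=(H^{1/4})_{ii},\qquad
W(H)=\tr H^{1/2}+\sum_{i\ne k:\ H_{ik}\ne0}v_iv_k .
\]

\begin{theorem}\label{thm:psd}
Given $H\succeq\mu I$ with $\mu>0$, a vector $b$ and $\eps\in(0,1/2]$, let $y_\star=H^{-1}b$. With probability at least $1-\eta$, one can compute $\hat y$ with $\norm{\hat y-y_\star}_H^2\le\eps\norm{y_\star}_H^2$ in
\[
\Ot\Big(\Big(\nnz(H)+\frac{W(H)}{\sqrt\mu}\Big)\log\frac1\eps\Big)
\]
operations. Here $\norm{y}_H^2=y^THy$. If row $i$ of $H$ has $s_i$ nonzero entries, then
\begin{equation}\label{eq:W}
W(H)\le\min\Big\{\sum_is_i\,(H^{1/2})_{ii},\ \ 2\big(\tr H^{1/4}\big)^2\Big\}.
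\end{equation}
\end{theorem}

The first term in \eqref{eq:W} improves on accelerated coordinate descent \cite{AQRY,NS}, whose bound has $(H_{ii})^{1/2}$ in place of $(H^{1/2})_{ii}$. When $\mu$ is the smallest eigenvalue and every $s_i\le s$, it gives time $\Ot(ns\sqrt{\bar\kappa_{1/2}})$. The second term gives time $\Ot(n^2\sqrt{\bar\kappa_{1/4}})$ for dense matrices, the endpoint of the range $p>1/4$ obtained in \cite{DS}.

\subsection{Generalized linear objectives}

The operator $P$ is linear and is built only once, so it can also precondition a nonlinear problem.

\begin{corollary}
Let $F(x)=\sum_i\phi_i(\langle a_i,x\rangle)$, where $0<\gamma_0\le\phi_i''\le\gamma_1$ and each $\phi_i'$ can be evaluated in constant time. Suppose that $A^TA\succeq\sigma^2I$, and that $\sigma,\gamma_0,\gamma_1$ are given. With probability at least $1-\eta$, the suboptimality of any starting point can be reduced by a factor $\eps\in(0,1/2]$ in $\Ot\big(\sqrt{\gamma_1/\gamma_0}\;\T(A,\sigma^2)\log(1/\eps)\big)$ operations.
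\end{corollary}

\begin{proof}
By \eqref{eq:main} with $\mu=\sigma^2$, we have $\frac{\gamma_0}{8J}P^{-1}\preceq\nabla^2F\preceq\gamma_1P^{-1}$. Nesterov's accelerated method \cite[Section 2.2]{Nes}, run in the inner product $x^TP^{-1}y$, therefore needs $O(\sqrt{J\gamma_1/\gamma_0}\,\log(1/\eps))$ iterations. Each uses one gradient and one application of $P$.
\end{proof}

\section{The Singular Values of an Arbitrary Sparse Matrix}\label{sec:spectrum}

We now turn to a problem in which the conditioning disappears from the running time altogether.

\begin{theorem}\label{thm:spectrum}
Given any $A\in\R^{n\times d}$ and $\eps,\eta\in(0,1/2)$, there is a randomized algorithm which, with probability at least $1-\eta$, uses
\[
\nnz(A)\cdot\eps^{-6}\cdot\log^{O(1)}\!\big(\nnz(A)/(\eps\eta)\big)
\]
operations and returns a nonnegative diagonal $n\times d$ matrix $\widetilde\Sigma$ such that
\[
(1-\eps)\uin{A}\le\uin{\widetilde\Sigma}\le(1+\eps)\uin{A}
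\]
holds simultaneously for every unitarily invariant norm $\uin{\cdot}$.
\end{theorem}

This covers the nuclear norm, all Schatten $p$-norms with $p\ge1$, and all Ky Fan norms.

\medskip
\paragraph{\bf Proof sketch.}
As in \cite{MNSUW}, we count the singular values above a threshold by stochastic trace estimation, which reduces the task to regularized linear systems. A uniform regularizer would leave us with the cost $n\max_is_i$. We instead replace $AA^T$ by $AA^T+D^2$, with a diagonal matrix $D$ that is larger on the denser rows.

For the nuclear norm, take $D_{ii}=\eps\norm{A}_*\,s_i/\nnz(A)$. The nuclear norms of $[A,\,D]$ and $A$ differ by at most $\tr D=\eps\norm{A}_*$. Solving a system in $AA^T+D^2$ amounts to a ridge problem for $D^{-1}A$ with $\mu=1$. The following lemma shows that $\T(D^{-1}A,1)\le\nnz(A)(1+1/\eps)$, whatever the matrix $A$.

\begin{lemma}\label{lem:scaling}
Let $E=\diag(e_i)$ with all $e_i>0$, and let $\hat w_i$ be the weights of $\hat A=E^{-1}A$. Let $z_1\ge\dots\ge z_n$ be the numbers $s_i/e_i$ in decreasing order, and let $\sigma_1\ge\dots\ge\sigma_n$ be the singular values of $A$, padded with zeros if necessary. Then
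\[
\sum_is_i\hat w_i\le\sum_iz_i\sigma_i .
\]
\end{lemma}

\begin{proof}
By the polar decomposition, $(\hat A\hat A^T)^{1/2}=\hat AV^T$ for some $V$ with $\norm{V}_2\le1$. Hence
\[
\sum_is_i\hat w_i=\tr\big(\diag(s_i/e_i)\,AV^T\big).
\]
The $i$th singular value of $AV^T$ is at most $\sigma_i$, so the claim follows from von Neumann's trace inequality.
\end{proof}

Appendix \ref{app:spectrum} carries out this argument for all the Ky Fan norms, which together control every unitarily invariant norm.

\section{Summary and outlook}

We have shown that importance sampling, applied at all scales at once, solves sparse least squares problems at a rate set by the average singular value. The same method improves the running time for sparse positive definite systems, and approximates every unitarily invariant norm in nearly linear time.

The results have limits. For dense systems that are not positive definite, the range $p>1/2$ of \cite{DS} is better than our $p=1$. A scheme that samples both rows and columns might interpolate between the two. Our polylogarithmic factors are large, mainly because of Algorithm 2, and we have neither analyzed rounding errors nor tested the method in practice.

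It also remains open whether the nuclear-norm rate is attainable for smooth convex losses whose second derivatives may vanish. That would extend the present results to generalized linear objectives under the assumptions of \cite{NSW}.

\appendix
\section{Proofs}

We use two standard concentration bounds. In both, a \emph{sign} is a uniformly random element of $\{\pm1\}$.
\begin{enumerate}
\item[(C1)] For fixed symmetric $r\times r$ matrices $X_i$ with $\norm{\sum_iX_i^2}_2\le\nu$ and independent signs $\zeta_i$, we have $\Prob\big(\norm{\sum_i\zeta_iX_i}_2\ge t\big)\le2r\,e^{-t^2/(2\nu)}$ \cite{Tropp}. The case $r=1$ is Hoeffding's inequality.
\item[(C2)] For $X\succeq0$, the average of $O(\eps^{-2}\log(1/\eta))$ values $g^TXg$, with independent sign vectors $g$, lies in $[(1-\eps)\tr X,(1+\eps)\tr X]$ with probability at least $1-\eta$ \cite{RA}.
\end{enumerate}

\subsection{Refining a preconditioner}

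\begin{lemma}\label{lem:rich}
Let $B=\lambda I+A^T\Omega A$, with $\lambda>0$ and $\Omega\succeq0$ diagonal. Let $P=cI+A^TZA$ be symmetric with $\gamma B^{-1}\preceq P\preceq B^{-1}$, where $\gamma>0$. Then $R=\sum_{k=0}^{m-1}(I-PB)^kP$ is symmetric and satisfies
\[
\big(1-e^{-\gamma m}\big)B^{-1}\preceq R\preceq B^{-1}.
\]
Moreover, $ARA^T$ can be applied using $O(m)$ products with $H$ and $Z$, and $O(mn)$ other operations.
\end{lemma}

\begin{proof}
The matrix $X=B^{1/2}PB^{1/2}$ has eigenvalues in $[\gamma,1]$, and $B^{1/2}RB^{1/2}=I-(I-X)^m$. This proves the first claim.

The vector $RA^Ty$ is the $m$th iterate of $x_{k+1}=x_k+P(A^Ty-Bx_k)$, started from $x_0=0$. By induction $x_k=A^Tz_k$, where $z_0=0$ and
\[
r_k=y-\lambda z_k-\Omega Hz_k,\qquad z_{k+1}=z_k+cr_k+ZHr_k .
\]
Finally, $ARA^Ty=Hz_m$.
\end{proof}

\begin{lemma}\label{lem:dual}
Suppose that $P_0$ satisfies \eqref{eq:inv}, and let $\xi\in(0,1]$. There is a symmetric matrix $Y$ with
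\[
(H+\mu I)^{-1}\preceq Y\preceq(1+\xi)(H+\mu I)^{-1}
\]
whose application costs as much as $O(J(J+\log(1/\xi)))$ products with $H$ and $Z_0$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:rich} with $B=N_0$, $P=P_0$ and $m=\lceil\alpha^{-1}\log(2^J/\xi)\rceil$, and put $Y=\mu^{-1}(I-ARA^T)$. We have $(H+\mu I)^{-1}=\mu^{-1}(I-AN_0^{-1}A^T)$ and $AN_0^{-1}A^T\preceq I$. Therefore
\[
0\preceq Y-(H+\mu I)^{-1}=\mu^{-1}A(N_0^{-1}-R)A^T\preceq\xi\,2^{-J}\mu^{-1}I\preceq\xi(H+\mu I)^{-1},
\]
where the last step uses $\norm{H}_2+\mu\le2^J\mu$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:sample}}\label{app:sampling}

Let $t=\delta/(4J)$, so that $t^2/(4\rho)=\Lambda$. We show that, with high probability, after $k$ rounds
\begin{equation}\label{eq:round}
(1-t)^kN_j\preceq B(\omega)\preceq(1+t)^kN_j .
\end{equation}
This holds for $k=0$. For any $k\le J$ it implies that $\omega$ is accurate, because $(1+t)^J\le e^{\delta/4}\le1+\delta/2$ and $(1-t)^J\ge1-\delta/4$. Condition on the past, assume \eqref{eq:round} at the start of a round, and write $B=B(\omega)$ and $\Omega=\diag(\omega)$.

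\medskip
\paragraph{\bf Estimating the scores.}
We have $\frac12N_j\preceq B\preceq2N_j$ and $\frac\alpha4N_j^{-1}\preceq P_{j+1}\preceq N_j^{-1}$, so
\[
\frac\alpha{16}B^{-1}\preceq\frac12P_{j+1}\preceq B^{-1}.
\]
Lemma \ref{lem:rich}, with $m=\lceil(16/\alpha)\log(4/\rho)\rceil$, gives $R$ with $(1-\rho/4)B^{-1}\preceq R\preceq B^{-1}$. Put $K=\Omega^{1/2}ARA^T\Omega^{1/2}$. Since $A^T\Omega A\preceq B$, we have $0\preceq K\preceq I$ and $\ell_i\le1$. Hence $|K_{ii}-\ell_i|\le\rho/4$.

Following \cite{BKS}, we estimate $K_{ii}$ by averaging $g[i]\,(Kg)[i]$ over $q=\lceil32\Lambda/\rho^2\rceil$ independent sign vectors $g$. Each term equals $K_{ii}+\sum_{k\ne i}K_{ik}\,g[i]g[k]$. For fixed $i$, the products $g[i]g[k]$ are independent signs, and $\sum_kK_{ik}^2\le1$. By Hoeffding's inequality, the average misses $K_{ii}$ by more than $\rho/4$ with probability at most $2e^{-q\rho^2/32}\le2e^{-\Lambda}$.

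Thus all the estimates are within $\rho/2$ of the $\ell_i$, except with probability $2ne^{-\Lambda}$. In that case light rows have $\ell_i\le2\rho$, and the other rows of positive weight have $\ell_i\ge\rho/2$. The stated operation count follows because $J$, $q$ and $m$ are all $\Ot(1)$.

\medskip
\paragraph{\bf Halving.}
For a light row let $X_i=\omega_iB^{-1/2}a_ia_i^TB^{-1/2}$. The new matrix $B'$ satisfies
\[
B^{-1/2}(B'-B)B^{-1/2}=\sum_{i\text{ light}}\zeta_iX_i
\]
with independent signs $\zeta_i$. We have $X_i^2=\ell_iX_i$ and $\sum_iX_i\preceq I$, so $\sum_iX_i^2\preceq2\rho I$. All the $X_i$ are supported on a common subspace of dimension at most $n$. By (C1), the sum has norm at most $t$ except with probability $2ne^{-t^2/(4\rho)}=2ne^{-\Lambda}$. This gives \eqref{eq:round} for the next round. Over all $J$ rounds, the failure probability is at most $4nJe^{-\Lambda}=\eta/(2J)$.

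\medskip
\paragraph{\bf The support.}
Give each row its own sequence of fair coins for level $j$, and use the next unused coin whenever the row is light. Let $k_i$ be the least integer $k\ge0$ such that
\begin{equation}\label{eq:ki}
2^{-k}\le\max\big\{2^{-J},\ 4\tau_i(\lambda_j)/\rho\big\}.
\end{equation}
Let $S_j^*$ be the set of rows whose first $k_i$ coins are heads. The $k_i$ are deterministic, so $S_j^*$ has the stated distribution.

Suppose that no round fails and that row $i$ ends with weight $2^k$. Then its first $k$ coins were heads. If it was light in every round, then $k=J$. Otherwise, in some round,
\[
\rho/2\le\ell_i\le2\omega_i\tau_i(\lambda_j)\le2\cdot2^k\tau_i(\lambda_j).
\]
In both cases \eqref{eq:ki} holds, so $k\ge k_i$ and $i\in S_j^*$. \qed

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:psd}}\label{app:main}

Run Algorithm 2 for $j=J-1,\dots,0$. Call the run \emph{successful} if the conclusion of Lemma \ref{lem:sample} holds at every level. By induction on the level, Lemmas \ref{lem:cycle} and \ref{lem:sample} show that this has probability at least $1-\eta/2$. In a successful run, $P=P_0$ satisfies \eqref{eq:main}, by \eqref{eq:inv} and \eqref{eq:params}.

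Let $T_j^*=S_j^*\cup\dots\cup S_{J-1}^*$ and
\[
\mathcal C=\sum_{j=0}^{J-1}2^j\cost(T_j^*).
\]
In a successful run $T_j\subseteq T_j^*$, so by Lemma \ref{lem:cost} each $Z_j$ can be applied in $O(\mathcal C)$ operations. The whole construction then takes $\Ot(\cost([n])+\mathcal C)$ operations. The scores $\tau_i(\lambda)$ decrease with $\lambda$, so $T_j^*$ contains each $i$ independently with probability at most
\begin{equation}\label{eq:incl}
\min\{1,\ u+x_{ij}\},\qquad\text{where }u=J2^{-J}\text{ and }x_{ij}=4J\tau_i(\lambda_j)/\rho .
\end{equation}

\medskip
\paragraph{\bf Sparse rows.}
By \eqref{eq:params} and \eqref{eq:tau} with $\theta=1/2$, we have $2^j\tau_i(\lambda_j)\le2w_i/\sqrt\mu$. Also $\sum_{j<J}2^ju\le J$. With the cost \eqref{eq:cost}, this gives
\[
\E\,\mathcal C\le J\nnz(A)+\frac{8J^2}\rho\sum_i\frac{s_iw_i}{\sqrt\mu}=\Ot(\T(A,\mu)).
\]

To turn this into a bound with high probability, interleave $r=\lceil\log_2(2/\eta)\rceil$ independent runs, each with $\eta/r$ in place of $\eta$. Let each run finish by applying $Z_0$ once, and keep the first one to finish. With probability at least $1-\eta/2$, all the runs are successful. By Markov's inequality, with probability at least $1-2^{-r}\ge1-\eta/2$, at least one has $\mathcal C\le2\,\E\,\mathcal C$.

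When both events occur, the total time is $\Ot(\cost([n])+\E\,\mathcal C)$. The cost of applying $Z_0$ does not depend on the vector, so it obeys the same bound. Applying $P_0=c_0I+A^TZ_0A$ takes $O(\nnz(A))$ further operations. This proves Theorem \ref{thm:main}.

\medskip
\paragraph{\bf An explicit positive definite matrix.}
Take $A=H^{1/2}$, so that $\norm{A}_F^2=\tr H$. Each of the $J$ principal submatrices indexed by the sets $T_j$ can be extracted once in $O(\nnz(H))$ operations. We may then use
\[
\cost(S)=|S|+\#\{(i,k)\in S\times S:\ i\ne k,\ H_{ik}\ne0\}.
\]
By \eqref{eq:incl} and independence, distinct indices $i$ and $k$ both lie in $T_j^*$ with probability at most
\[
\min\{1,u+x_{ij}\}\cdot\min\{1,u+x_{kj}\}\le2u+x_{ij}x_{kj}.
\]
By \eqref{eq:params} and \eqref{eq:tau} with $\theta=1/4$, we have $2^j\tau_i(\lambda_j)\tau_k(\lambda_j)\le2v_iv_k/\sqrt\mu$. Bounding the term $|S|$ as before, we obtain
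\[
\E\,\mathcal C=\Ot\big(\nnz(H)+W(H)/\sqrt\mu\big),
\]
and interleaving again gives this bound with probability at least $1-\eta$.

Now take $Y$ from Lemma \ref{lem:dual} with $\xi=1$. Since $H\succeq\mu I$, we have $\frac14H^{-1}\preceq\frac12Y\preceq H^{-1}$. The iteration $y_{k+1}=y_k+\frac12Y(b-Hy_k)$, started from zero, therefore multiplies $\norm{y_k-y_\star}_H$ by at most $3/4$ at each step. This proves the running time in Theorem \ref{thm:psd}.

For \eqref{eq:W}, note that $v_i^2\le(H^{1/2})_{ii}$ by Cauchy--Schwarz. The first bound follows from $v_iv_k\le(v_i^2+v_k^2)/2$, as row $i$ has $s_i-1$ nonzero entries off the diagonal. The second follows from $\sum_iv_i=\tr H^{1/4}$ and $\tr H^{1/2}\le(\tr H^{1/4})^2$. \qed

\subsection{Proof of Theorem \ref{thm:spectrum}}\label{app:spectrum}

After transposing if necessary, we may assume that $n\le d$. Write $m=\nnz(A)$ and $K_l=\sigma_1+\dots+\sigma_l$. We assume $\eps\le1/100$ and obtain relative error $8\eps$, which suffices after rescaling $\eps$. The algorithm calls $\eps^{-1}\log^{O(1)}(n/\eps)$ randomized subroutines. We divide the failure probability evenly among them and assume below that they all succeed. In this proof, $\Ot$ hides powers of $\log(m/(\eps\eta))$.

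We proceed in stages $k=1,2,4,\dots$, with $k\le n$. Stage $k$ starts from a number $K$ with
\begin{equation}\label{eq:guess}
K_k/4\le K\le K_k ,
\end{equation}
and produces, for every $l$ with $k\le l\le\min\{2k,n\}$, an estimate satisfying
\begin{equation}\label{eq:stage}
(1-3\eps)K_l\le\widetilde K_l\le(1+8\eps)K_l .
\end{equation}
Then $\widetilde K_{2k}/2$ satisfies \eqref{eq:guess} for the next stage. For $k=1$, the power method with a random start finds a suitable $K$ using $O(\log(n/\eta))$ products with $H$ \cite{KW}.

\medskip
\paragraph{\bf Regularizing.}
Let $D$ be diagonal with
\[
D_{ii}=\eps K\Big(\frac{s_i}m+\frac1k\Big).
\]
Let $\gamma_1\ge\dots\ge\gamma_n$ be the singular values of $[A,\,D]$, so that the $\gamma_i^2$ are the eigenvalues of $G=AA^T+D^2$. Put $\Gamma_l=\gamma_1+\dots+\gamma_l$. We have $G\succeq AA^T$, and the $l$ largest entries of $D$ sum to at most $\eps K(1+l/k)$. The triangle inequality for the Ky Fan norms gives
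\begin{equation}\label{eq:Gamma}
K_l\le\Gamma_l\le(1+3\eps)K_l\qquad\text{for }k\le l\le\min\{2k,n\}.
\end{equation}
Moreover, $\gamma_n\ge\eps K/k$ and $\gamma_1\le\sigma_1+2\eps K\le5K$.

\medskip
\paragraph{\bf Solving shifted systems.}
Fix $t>0$. Let $E=(D^2+t^2I)^{1/2}$ and $\hat A=E^{-1}A$, so that $G+t^2I=E(\hat A\hat A^T+I)E$. The numbers $z_i$ of Lemma \ref{lem:scaling} satisfy
\[
\max_iz_i\le\frac m{\eps K},\qquad\sum_iz_i\le\frac{km}{\eps K}.
\]
Under these two constraints, $\sum_iz_i\sigma_i$ is largest when the first $k$ of the $z_i$ equal $m/(\eps K)$. Hence
\[
\sum_is_i\hat w_i\le\frac m{\eps K}\,K_k\le\frac{4m}\eps .
\]
Thus $\T(\hat A,1)=O(m/\eps)$, and the corresponding $J$ is $O(\log(m/\eps))$.

Apply the construction of Theorem \ref{thm:main} to $\hat A$ with $\mu=1$, and let $Y$ be given by Lemma \ref{lem:dual} with $\xi=\eps/8$. The symmetric matrix
\[
X=\frac{t^2}{1+\eps/8}\,E^{-1}YE^{-1}
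\]
can be constructed and applied in $\Ot(m/\eps)$ operations. By the min--max principle, its eigenvalues $x_1\le\dots\le x_n$ satisfy
\[
\frac1{1+\eps/8}\cdot\frac{t^2}{\gamma_i^2+t^2}\le x_i\le\frac{t^2}{\gamma_i^2+t^2}.
\]
In particular $x_i\in[0,1]$. If $\gamma_i\ge(1+\eps)t$, then $x_i\le1/(2+2\eps)\le\frac12-\frac\eps8$. If $\gamma_i<t/(1+\eps)$, then $\gamma_i^2\le(1-\eps)t^2$, and so $x_i\ge(\frac12+\frac\eps4)/(1+\frac\eps8)\ge\frac12+\frac\eps8$.

\medskip
\paragraph{\bf Counting singular values.}
Let $\mathcal N(t)=\#\{i:\gamma_i\ge t\}$. Put $q=\lceil32\eps^{-2}\log(n/\eps)\rceil$ and
\[
f(x)=\sum_{0\le r\le q/2}\binom qrx^r(1-x)^{q-r}.
\]
On $[0,1]$, this polynomial is the probability that a binomial variable with parameters $q$ and $x$ is at most $q/2$. By Hoeffding's inequality, $f\ge1-\eps/n$ on $[0,\frac12-\frac\eps8]$ and $f\le\eps/n$ on $[\frac12+\frac\eps8,1]$. Therefore $f(X)\succeq0$ and
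\[
(1-\eps)\,\mathcal N\big((1+\eps)t\big)\le\tr f(X)\le\mathcal N\big(t/(1+\eps)\big)+\eps .
\]
Estimate this trace by (C2), and replace the estimate by zero if it is less than $1/2$. Since $\mathcal N$ takes integer values, the result $\widetilde{\mathcal N}(t)$ satisfies
\[
(1-\eps)^2\,\mathcal N\big((1+\eps)t\big)\le\widetilde{\mathcal N}(t)\le(1+\eps)^2\,\mathcal N\big(t/(1+\eps)\big).
\]
The coefficients of $f$ are computed once, in $O(q^2)$ operations. By Horner's rule, each estimate takes $\Ot(\eps^{-4})$ applications of $X$, or $\Ot(m/\eps^5)$ operations.

Compute these estimates at the $O(\eps^{-1}\log(n/\eps))$ points $t_r=(1+\eps)^r\eps K/k$, $r\ge0$, that do not exceed $5K$. Extend $\widetilde{\mathcal N}$ to be constant on each interval $[t_r,t_{r+1})$, equal to $n$ below $t_0$, and zero beyond the last interval. Then for all $t>0$,
\[
(1-\eps)^2\,\mathcal N\big((1+\eps)t\big)\le\widetilde{\mathcal N}(t)\le(1+\eps)^2\,\mathcal N\big(t/(1+\eps)^2\big).
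\]
We have $\Gamma_l=\int_0^\infty\min\{l,\mathcal N(t)\}\,dt$. A change of variables shows that
\[
\widetilde K_l=\int_0^\infty\min\{l,\widetilde{\mathcal N}(t)\}\,dt
\quad\text{satisfies}\quad
\frac{(1-\eps)^2}{1+\eps}\,\Gamma_l\le\widetilde K_l\le(1+\eps)^4\,\Gamma_l .
\]
Together with \eqref{eq:Gamma}, this proves \eqref{eq:stage}. Each integral is a sum over the grid, so all the stages together take $\Ot(m/\eps^6)$ operations.

\medskip
\paragraph{\bf From Ky Fan norms to all norms.}
Set $K_0=\widetilde K_0=0$, and let $\widehat K$ be the least concave nondecreasing majorant of $\widetilde K$ on $\{0,\dots,n\}$. It can be computed in $O(n)$ operations. The sequence $(1+8\eps)K_l$ is itself such a majorant, so $\widehat K_0=0$ and \eqref{eq:stage} holds for $\widehat K$.

Let $\widetilde\Sigma$ have diagonal entries $\widehat K_l-\widehat K_{l-1}$. These are nonnegative and nonincreasing, so the $l$th Ky Fan norm of $\widetilde\Sigma$ is $\widehat K_l$. Ky Fan's dominance theorem \cite[Theorem IV.2.2]{Bhatia} states that an inequality between two matrices in every Ky Fan norm holds in every unitarily invariant norm. Hence
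\[
(1-3\eps)\uin{A}\le\uin{\widetilde\Sigma}\le(1+8\eps)\uin{A}
\]
for all such norms. \qed

\end{document}
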